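# The Optimal Insertion–Query Tradeoff for Range Reporting in External Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** LSM-trees and buffered B-trees support insertions in $O((\log N)/B)$ amortized I/Os and one-dimensional range queries in $O(\log N+K/B)$ I/Os. Yi proved these bounds optimal in the indexability model when the B-tree height $h=\log_B N$ is constant. We determine the tradeoff for general $h$, in the cell-probe model. For $\Theta(\log N)$-bit keys, and in the parameter range stated below, insertion cost $O(u/B)$ and query cost $O(q+K/B)$ are achievable if and only if

$$\min(u,q)\cdot\log\Big(2+h\,\frac{\max(u,q)}{\min(u,q)}\Big)=\Omega(\log N).$$

Both directions are new. A deterministic, linear-space structure improves both classical bounds simultaneously by a factor $\Theta(\log h)$. The matching lower bound is unconditional and allows randomization, errors and arbitrary encoding of the data.

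## 1. Introduction

We maintain a set of at most $N$ distinct $w$-bit keys under insertions. A query $[x,y]$ must report the $K$ stored keys in that interval. A disk block holds $B$ words, the cache holds $M$ words, and only block transfers are charged. A structure has *costs* $(u,q)$ if insertions take $O(u/B)$ amortized I/Os and queries take $O(q+K/B)$ I/Os. Throughout, $h=\log_B N$ and logarithms are binary.

### Previous results

We state these for $M\le N^{1-\varepsilon}$.

**Upper bounds.** The LSM-tree [13] and the stepped-merge tree [11], both with fractional cascading, and the buffered search trees of [1, 4, 5] give the costs

$$(\ell\log_\ell N,\ \log_\ell N)\qquad\text{and}\qquad(\log_\ell N,\ \ell\log_\ell N)\tag{1}$$

for $2\le\ell\le\min(B,M/B)$; see [18, Table 1]. Yi [18] described the balanced point $u=q=\log N$ as a barrier that had stood since 1996.

For exact-match queries, Iacono and Pătraşcu [10] broke this barrier by hashing; see also [7]. They asked whether predecessor search and range reporting could be improved too. We know of no such improvement in the buffered regime $u\ll B$.

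**Lower bounds.**

- In the dynamic indexability model, which treats records as indivisible, Yi [18] proved $q\log(u/q)=\Omega(\log B)$ for $q=O(\log B)$, and $u\log q=\Omega(\log B)$ for all $q$. These bounds reach $\log N$ only when $h=O(1)$.
- In the comparison model, Brodal and Fagerberg [4] proved $q\log(u\log^2N)=\Omega(\log N)$ and $q\ge N/(M(M/B)^{O(u)})$.
- In the cell-probe model, Iacono and Pătraşcu [10], improving on Verbin and Zhang [16], proved $q=\Omega(\log N/\log u)$ for bounded-error membership queries when $B\ge\log N$ and $2\le u\le B/2$. This gives no superconstant bound on $u$ once $q\ge\log N$.
- Wang, Lu and Chen [17] recently proved tight bounds in a restricted model of merged sorted runs.

Bounds in restricted models need not survive bit manipulation. Even the comparison bound for external sorting has recently been beaten for integer keys [12].

### New results

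**Theorem 1 (upper bound).** *Let $w=\Theta(\log N)$, $\log N\le w\le B\le N$ and $M\ge Bw$. There is a deterministic, linear-space structure with costs*

$$u=q=\frac{\log N}{\log(2+h)}.$$

*The query bound is worst-case. The structure also answers predecessor queries in $O(q)$ I/Os.*

Define

$$\Psi(u,q)=\min(u,q)\cdot\log\Big(2+h\,\frac{\max(u,q)}{\min(u,q)}\Big).$$

**Theorem 2 (lower bound).** *Fix $0<\varepsilon\le1/3$, and suppose that*

$$5\log N\le w=O(\log N),\qquad w^{10/\varepsilon}\le B\le M\le N^{1-\varepsilon},\qquad 1\le u,q\le B^{1-\varepsilon}.$$

*Consider a randomized cell-probe structure that handles any sequence of at most $N$ insertions with at most $uN/B$ expected probes. Suppose it answers any query with at most $q(1+K/B)$ expected probes, and correctly with probability at least $2/3$. Then $\Psi(u,q)=\Omega(\log N)$.*

**Corollary 3 (the tradeoff).** *Assume the parameter conditions of Theorem 2 and $M\ge B^{1+\varepsilon}$. Then costs $(u,q)$ are achievable if and only if $\Psi(u,q)=\Omega(\log N)$.*

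*Proof.* Necessity is Theorem 2. For sufficiency, let $\rho=\max(u,q)/\min(u,q)$. If $\rho\le2+h$, then $\log(2+h\rho)\le2\log(2+h)$, and Theorem 1 applies. Otherwise take $\ell=\lfloor\min(\rho,B^{\varepsilon/2})\rfloor$. Then $\log(2+h\rho)=O(\log\ell)$, so $\log_\ell N=O(\min(u,q))$, and one of the pairs in (1) applies. ∎

Two consequences follow in this parameter range.

1. If either of $u,q$ is $\log N$, the optimal value of the other is $\Theta(\log N/\log(2+h))$. So the classical barrier holds exactly when the B-tree has constant height.
2. Polylogarithmic $q$ forces $u=\Omega(\log N/\log\log N)$. For exact-match queries and $M=N^{\Omega(1)}$, $u=O(\log\log N)$ suffices [10]. This is an unconditional exponential gap between the insertion overheads of ordered and unordered indexes.

Like [18], we study insertions. Theorem 2 also applies to structures that support deletions, but Theorem 1 does not provide them. Query costs are per query, not amortized.

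### Ideas used from earlier work

The data structure builds on buffer trees [1]. It uses the observation that short pieces of keys are cheap to move [10], a variant of fractional cascading [6], and the van Emde Boas device of keeping extreme keys out of the recursion [8].

The lower bound nests Yi's round-robin workload [18] across $\Theta(h)$ time scales, in two different ways. Its analysis uses chronograms [9], the information-transfer tree [15], and information complexity [2, 3]. Lemma 11 is a relative of the lower bounds for lopsided set disjointness [14].

## 2. The data structure

A buffered trie of fanout $\lambda$, with about $\lambda$ blocks per buffer, has insertion cost $O((\log_\lambda N)/B)$. Its queries are slow because they read $\lambda$ blocks per node. We cut the trie into $\lambda$ stages and arrange that a query pays this factor in only one stage, unless its output covers the cost.

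If $h<16$, a classical buffered tree proves Theorem 1. Otherwise let $\lambda=2^b$ be the largest power of two with $\lambda^4\le h$, and put

$$d=\lceil w/(\lambda b)\rceil,\qquad \Lambda=\lambda d=\Theta(\log N/\log(2+h)).$$

Pad each key to $\lambda$ *letters*, each consisting of $d$ digits of $b$ bits. Since $h\log B\le w\le B$, we have

$$\lambda^2\log B\le d,\qquad db=O(w/\lambda),\qquad \Lambda=O(B).\tag{2}$$

### 2.1 Stages

For a string $\pi$ of fewer than $\lambda$ letters, *stage* $\pi$ handles keys that begin with $\pi$. Within this stage, "the letter" of a key is the one that follows $\pi$.

New keys are collected in the cache and passed, $B$ at a time, to the stage of the empty string. Any other stage $\pi a$ receives *shipments* of between $B$ and $3B$ keys from stage $\pi$, and is created by its first shipment. A stage has three parts.

**The directory** is a B-tree on the letters $a$ for which stage $\pi a$ exists. Its height is $O(1+db/\log B)=O(d)$.

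**The guard** consists of an unsorted log and a sorted array. Incoming keys are appended to the log. When the log holds at least $dB$ keys, it is sorted and merged into the array. We then *evict* as many batches of $B$ keys as possible without touching the $\Lambda B$ smallest or the $\Lambda B$ largest keys of the array. Hence:

> **(G)** For every evicted key $z$, the guard contains at least $\Lambda B$ keys smaller than $z$ and at least $\Lambda B$ keys larger than $z$.

The array has $O(\Lambda)$ blocks, so its index fits in $O(1)$ blocks. A range search in the guard costs $O(d+\text{output}/B)$.

**The trie** has fanout $\lambda$ and depths $0,\dots,d-1$. A node at depth $i$ is responsible for the letters with a given $i$-digit prefix. Nodes receive *batches* of at least $B$ and fewer than $2B$ keys. The root receives the batches evicted by the guard. The keys of a batch that share a letter form a *bundle*.

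### 2.2 Trie nodes

A node $\nu$ is created by its first batch, which it keeps forever as its *resident* batch. Resident keys take no part in the update rules below. The other keys of $\nu$ lie in a sorted *base* or in *pending* batches.

Let $n_\nu(a)$ be the number of base and pending keys with letter $a$. If $\nu'$ is the child responsible for $a$, define the *imported weight*

$$\iota_\nu(a)=\left\lfloor\frac{n_{\nu'}(a)+\iota_{\nu'}(a)}{\lambda^3}\right\rfloor.\tag{3}$$

If there is no such child, put $\iota_\nu(a)=0$.

**Arrival.** An arriving batch becomes pending. A bundle in it, of size $s$ and letter $a$, is declared *cold* if

$$s>\lambda\big(n_\nu(a)+\iota_\nu(a)\big),$$

where the right side is evaluated just before the arrival. Otherwise it is *hot*. The node keeps copies of the keys of its hot pending bundles in a sorted *hot array*, which is rewritten at every arrival.

**Rebuild.** When $\lambda$ batches are pending, or some $n_\nu(a)$ reaches $B$, load the base and the pending batches and do the following.

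1. For every $a$ with $n_\nu(a)\ge B$, ship all these keys to stage $\pi a$.
2. If $\nu$ has depth less than $d-1$, consider each of its $\lambda$ possible children. While at least $B$ keys remain for that child, form a batch by adding all the keys of one letter at a time until the size reaches $B$. Send the batch to the child.
3. Make the remaining keys the new base, and empty the hot array. After all outgoing batches have been processed recursively, recompute $\iota_\nu$.

Outgoing batches wait on disk during the recursion, so $O(\lambda B)$ words of cache suffice for a rebuild. The proper descendants of $\nu$ change only during rebuilds of $\nu$, so (3) stays valid between rebuilds.

The base has fewer than $\lambda B$ keys. At depth $d-1$ this holds because the node has only $\lambda$ letters. Between rebuilds, therefore, $n_\nu(a)<B$ for all $a$. Induction from the leaves gives

$$\sum_a n_\nu(a)\le3\lambda B,\qquad \sum_a\iota_\nu(a)\le\frac{\lambda\cdot6\lambda B}{\lambda^3}=\frac{6B}{\lambda}.\tag{4}$$

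The *header* of $\nu$ stores:

- all nonzero values $n_\nu(a)$ and $\iota_\nu(a)$, with their letters;
- the letter and batch number of each cold pending bundle;
- $O(\lambda)$ words of pointers and block boundaries.

The first two items comprise $O(\lambda B)$ entries of $O(w/\lambda)$ bits, by (2) and (4). So **the header occupies $O(1)$ blocks**. In particular, a rebuild costs $O(\lambda)$ I/Os, apart from directory operations and recursion.

### 2.3 Analysis

**Lemma 4.** *A stage spends $O(d/B)$ amortized I/Os per key it receives.*

*Proof.* The guard costs $O((\lambda+\log d)/B)$ per key. A key visits at most $d$ nodes. Apart from the hot array, an arrival costs $O(1)$, and a rebuild caused by $\lambda$ pending batches costs $O(1)$ per batch. Any other rebuild makes a shipment. We charge such rebuilds, and all directory operations, to the shipped keys at $O((\lambda+d)/B)$ each.

It remains to pay for the hot arrays. There are two kinds of hot bundles.

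*First kind: $n_\nu(a)<\iota_\nu(a)$ just before the arrival.* Fix $a$ and a period between rebuilds. All such bundles except the last have total size less than $\iota_\nu(a)$. The last has size at most $2\lambda\iota_\nu(a)$. By (4), the hot array never contains more than $3\lambda\cdot6B/\lambda=18B$ keys of this kind. They cost $O(1)$ per arrival.

*Second kind: $n_\nu(a)\ge\iota_\nu(a)$.* Here the bundle has size $s\le2\lambda n_\nu(a)$. Define the *company* of a nonresident key as the set of nonresident keys with its letter in its current node, or in its batch while it is in transit. Rebuilds never split a company, and a company has fewer than $3B$ keys.

An arrival of the second kind multiplies the company size of each arriving key by at least $1+1/(2\lambda)$. So a key takes part in $O(\lambda\log B)$ such arrivals in the stage. Each time, it stays in the hot array for at most $\lambda$ rewrites. The cost per key is $O(\lambda^2\log B/B)=O(d/B)$, by (2). ∎

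A key visits at most $\lambda$ stages, so insertions cost $O(\Lambda/B)$ amortized. Every node, and every guard except the first, holds at least $B$ keys. Hence the space is linear.

**Lemma 5 (lookup).** *All keys with a given letter $a$ in the trie of a stage can be retrieved in $O(d)$ I/Os.*

*Proof.* Follow the path of $a$. At each node, read the header, the resident batch, and the keys with letter $a$ in the base and the hot array. This takes $O(1)$ I/Os, since $n_\nu(a)<B$. Each cold pending bundle of $a$ costs another $O(1)$ I/Os. We show that there are $O(d)$ of them.

List these bundles from the deepest node to the shallowest, and by arrival time within a node. Let $s,s'$ be consecutive sizes in the list.

- If the two bundles are in the same node, then $s'>\lambda s$.
- Suppose the second is in a node $\nu$ that is $\delta\ge1$ levels higher. Then (3) gives $\iota_\nu(a)\ge\lfloor s/\lambda^{3\delta}\rfloor$. The value $\iota_\nu(a)$ has not changed since the second bundle arrived, because that bundle is still pending. As it is cold and $s'$ is an integer, $s'>s/\lambda^{3\delta}$.

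Now follow $\log_\lambda s$ along the list. It stays in $[0,\log(2B)]$. It rises by at least one at each step within a node. The fewer than $d$ other steps lower it by at most $3d$ in total. So the list has at most $4d+\log(2B)=O(d)$ entries. ∎

### 2.4 Queries

Every stage and node corresponds to an interval of keys. Given $[x,y]$, call a stage or node *inner* if its interval is contained in $[x,y]$. Inner stages and nodes are read in full. Each holds at least $B$ answers of its own, except possibly the first stage, so together they cost $O(1+K/B)$.

At most $2\lambda$ other stages meet $[x,y]$, because their strings are prefixes of $x$ or $y$. We search their guards and directories in $O(\Lambda+K/B)$ I/Os in total. This also finds the topmost inner stages.

It remains to search the tries of these stages. Let $x$ and $y$ share exactly $i$ leading letters, and consider such a stage $\pi$.

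- **$|\pi|<i$.** All answers have the same letter in this stage. Lemma 5 retrieves them in $O(d)$ I/Os.
- **$|\pi|=i$.** Read every node that meets $[x,y]$. At most $2d$ of them are not inner, and these cost $O(\lambda d)=O(\Lambda)$. There is at most one such stage.
- **$|\pi|>i$.** The query covers a prefix or a suffix of the stage's interval. If the guard gave fewer than $\Lambda B$ answers, then by (G) the trie contains none. Otherwise read every node that meets $[x,y]$, and charge the $O(\Lambda)$ overhead to the guard's answers.

The total is $O(\Lambda+K/B)$.

For predecessor queries, store with each child pointer and directory entry the largest key ever sent along it. Given $x$, search the guard and apply Lemma 5 in every stage on the path of $x$. Any candidate not covered by these searches was evicted in one of these stages and has a smaller letter than $x$ there.

Let $\pi$ be the deepest of these stages whose guard has a key at most $x$. If there is none, then by (G) no candidates remain. Otherwise (G) excludes the remaining candidates from deeper stages, and those from shallower stages are smaller than this guard key. So only $\pi$ matters. Read its nodes on the path of $x$ in full, and consult the maxima stored with their left-branching pointers and with the preceding directory entry. The total cost is $O(\Lambda)$. This proves Theorem 1. ∎

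## 3. The lower bound: framework

Cells have $Bw$ bits and $w$-bit addresses. A probe reads a cell and may rewrite it. The structure has free access to an $Mw$-bit cache, its random coins, and the number of operations so far.

Constants may depend on $\varepsilon$ and on the bound for $w/\log N$, and $o(1)$ refers to $N\to\infty$. We write $H$ for entropy and $I$ for mutual information. We use two standard facts repeatedly.

- *Superadditivity:* if $V_1,\dots,V_G$ are independent, then $\sum_g I(V_g;Z)\le I(V_1,\dots,V_G;Z)$.
- *The rectangle property:* the inputs giving a fixed transcript of a deterministic two-party protocol form a product set. In particular, independent inputs remain independent given the transcript.

### 3.1 Two propositions

Let $\ell\ge2$ be a power of two and let $m=\ell^L$, with $L\ge1$ an integer. Suppose that

$$w^3\le m\le N^{\varepsilon/8},\qquad umw^4\le B,\qquad\text{and put }k=\lfloor(\varepsilon/8)\log_mN\rfloor.\tag{5}$$

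Then $1\le k\le w$. Under (5) and the hypotheses of Theorem 2, we prove the following.

**Proposition 6.** *If $u\le w$, then $L=O(u/k+q/\ell)$.*

**Proposition 7.** $L=O(q/k+u/\ell)$.

*Proof of Theorem 2.* Let $s=\min(u,q)$ and $r=\max(u,q)$. We may assume $s\le\log N$, since $\Psi\ge s$.

Suppose first that $q<u$ and $u>B^{1/3}$. The membership bound of [10] quoted in Section 1 gives $q=\Omega(h)$. (A constant number of copies and truncation of long queries provide the small constant error that it requires.) Also $\log(u/q)=\Omega(\log B)$, so $\Psi=\Omega(\log N)$.

In the remaining cases, put $B_0=B^{1-\varepsilon/2}$ if $u\le q$, and $B_0=B^{1/2}$ otherwise. Then $uB_0w^4\le B$ and $r=o(B_0)$. Let

$$m_0=\min(B_0,N^{\varepsilon/8}),\qquad \ell_0=2+hr/s.$$

Let $\ell$ be the largest power of two not exceeding $\min(\ell_0,m_0)$, and let $L=\lfloor\log_\ell m_0\rfloor$. Then $\sqrt{m_0}\le m\le m_0$. So (5) holds for large $N$, $\log m=\Theta(\log B)$, and $k=\Theta(h)$. The appropriate proposition gives

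$$L=O(s/h+r/\ell).$$

We claim that $L=O(s/h)$.

- If $\ell_0\le m_0$, then $r/\ell\le2s/h$.
- If $\ell_0>m_0=B_0$, then $r/\ell=o(1)$, while $L\ge1$.
- If $\ell_0>m_0$ and $m_0<B_0$, then $h=O(1)$ and $L=1$, while $s\ge1$.

Therefore $\Psi\ge s\log\ell=\Omega(hL\log\ell)=\Omega(h\log m)=\Omega(\log N)$. ∎

### 3.2 Common tools

Both hard inputs are built from nested *phases*. A phase has $m$ *rounds* and $G$ *groups*, where $Mw=o(G)$. In each round, each group receives one key. Every key ends with its insertion number, which makes the keys distinct, followed by an independent uniform *payload* of $v=\lceil\log N\rceil$ bits.

Let $S$ be an interval of $|S|$ rounds, and let $V_S$ be the payloads that the $G$ groups receive during $S$. At a given time, a cell *belongs to $S$* if the last insertion that probed it was made during $S$.

For a later time $\tau$, let $T(S,\tau)$ be the set of cells that are probed during $S$ and probed again by an insertion between the end of $S$ and $\tau$. When the second argument is a round, we mean the end of that round. The *patch* $\Delta(S,\tau)$ lists the cache and the addresses and contents of these cells, all as of the end of $S$. It has a prefix-free encoding with $O(Mw+Bw|T(S,\tau)|)$ bits.

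**Lemma 8 (replay).** *Given the coins, the state before $S$, the patch $\Delta(S,\tau)$, and the insertions between $S$ and $\tau$, one can compute a state that agrees with the true state at $\tau$ except on cells that belong to $S$.*

*Proof.* Apply the patch to the state before $S$. The result differs from the state after $S$ only on cells that are probed during $S$ and not again up to $\tau$. So the later insertions can be simulated exactly. ∎

For a round $t$ after $S$, put

$$x(S,t)=\frac{B\cdot\mathbb E|T(S,t)|}{G|S|}.$$

**Lemma 9 (decoding).** *Suppose $I(V_S;Z)=O(Bw\,\mathbb E|T(S,t)|+Mw+\xi G)$. If each group's payloads in $S$ are guessed from $Z$ and independent randomness, then the success probability, averaged over the groups, is at most $O(x(S,t)+\xi)+o(1)$.*

*Proof.* If the guess for group $g$ succeeds with probability $p_g$, Fano's inequality shows that $Z$ has at least $p_g|S|v-1$ bits of information about that group's payloads. Sum over $g$, apply superadditivity, and divide by $G|S|v$. ∎

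A probe is *internal* to a phase if it and the previous probe to the same cell lie in different rounds of that phase. In our inputs, two phases are either disjoint or one lies within a single round of the other. So each probe is internal to at most one phase. Define the *load* of a phase by

$$\bar u=\frac{B}{mG}\,\mathbb E[\text{number of internal probes}].$$

**Lemma 10 (counting).** *There are two ways to assign to each round $t$ a family $\mathcal F(t)$ of disjoint intervals of earlier rounds. For uniform $t$ they satisfy, respectively:*

1. $\mathbb E|\mathcal F(t)|=L(\ell-1)/2$ *and* $\mathbb E\sum_{S\in\mathcal F(t)}x(S,t)\le(\ell-1)\bar u$;
2. $|\mathcal F(t)|\le L$, $\ \mathbb E|\mathcal F(t)|=L/2$, *and* $\mathbb E\sum_{S\in\mathcal F(t)}x(S,t)\le2\bar u/\ell$.

*Proof.* Build a complete $\ell$-ary tree on the rounds, and identify each node with its interval. Count $t$ among its own ancestors.

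(1) Take all left siblings of the ancestors of $t$. For a node $S$, let $y_S$ be the expected number of probes in right siblings of $S$ whose previous probe is in $S$. Then $S\in\mathcal F(t)$ with probability at most $(\ell-1)|S|/m$, and in that case $x(S,t)\le By_S/(G|S|)$. Each internal probe is counted in just one $y_S$, so $\sum_S y_S\le\bar umG/B$. Summing over $S$ gives the bound.

(2) For each ancestor $S'$ of $t$ with at least $\ell/2$ left siblings, take the union $S$ of those siblings. Let $z_{S'}$ be the expected number of probes in $S'$ whose previous probe is in $S$. Then $t\in S'$ with probability $|S'|/m$, and in that case $x(S,t)\le2Bz_{S'}/(G\ell|S'|)$. Again $\sum_{S'}z_{S'}\le\bar umG/B$.

In both cases, the claim about $|\mathcal F(t)|$ holds because the $L$ base-$\ell$ digits of $t$ are uniform. ∎

## 4. Proof of Proposition 6

We construct an input in which every key is in a group at each of $k$ time scales. Normally a group's key range also contains many older keys, so a query on it may be slow. But the structure cannot afford to check whether those older keys exist. It must therefore treat almost every group as if its range were new, and it pays for this at all $k$ scales.

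### 4.1 A hiding lemma

Bob has tables $Y_1,\dots,Y_G$, each with $D\ge2$ entries. All entries are independent samples from one finite distribution. Alice has $X=(X_1,\dots,X_G)$.

- In *world $0$*, $X_g=(J_g,Y_g[J_g])$ for all $g$, where the indices $J_g$ are independent and uniform.
- *World $g$* is the same, except that the second component of $X_g$ is a fresh independent sample.

**Lemma 11.** *Suppose that in world $0$ a deterministic protocol has Alice send at most $aG$ bits and Bob send at most $bG$ bits in expectation. Let $\Pi$ be its transcript. Then the total variation distance between the laws of $(X,\Pi)$ in worlds $0$ and $g$, averaged over $g$, is $O(\sqrt{a+b/D})$.*

*Proof.* All information quantities refer to world $0$. Let $W_g=(X_{<g},Y_{>g})$. The pairs $(X_g,Y_g)$ are independent, so the chain rule gives

$$\sum_g I(X_g;\Pi\mid Y_g,W_g)\le\sum_g I(X_g;\Pi\mid Y,X_{<g})=I(X;\Pi\mid Y)\le aG.$$

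Symmetrically, $\sum_g I(Y_g;\Pi\mid X_g,W_g)\le bG$.

Fix $g$ and a value of $W_g$. Under this conditioning, put $\alpha=I(X_g;\Pi\mid Y_g)$ and $\beta=I(Y_g;\Pi\mid X_g)$. Alice can sample $X_{>g}$ privately and Bob can sample $Y_{<g}$ privately. This gives one private-coin protocol on inputs $(X_g,Y_g)$, valid in both worlds.

Let $\mathsf d$ denote Hellinger distance. We use the following standard facts [2]:

- $\mathsf d$ is a metric, and total variation distance is at most $\sqrt2\,\mathsf d$.
- $\mathsf d^2$ is jointly convex and is at most the Kullback–Leibler divergence.
- The transcript laws of a private-coin protocol satisfy the cut-and-paste identity $\mathsf d(P_{xy},P_{x'y'})=\mathsf d(P_{x'y},P_{xy'})$.

Choose distinct uniform indices $i,i'$ and independent samples $z,z'$. Let $x=(i,z)$ and $x'=(i',z')$. Let input $y$ tell Bob to put $z,z'$ in entries $i,i'$ and to sample the other entries privately. Let input $y'$ specify only that entry $i'$ is $z'$. We claim that

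$$\mathbb E\,\mathsf d^2(P_{xy},P_{x'y})\le4\alpha,\qquad \mathbb E\,\mathsf d^2(P_{x'y},P_{x'y'})\le\frac{\beta}{D-1}.$$

For the first inequality, convexity lets us fix Bob's whole table. Each of the two laws then has expected squared distance at most $\alpha$ from the law of $\Pi$ given the table alone.

For the second, the left side is at most the average of $I(Y_g[i];\Pi\mid X_g=x')$ over $x'$ and $i\ne i'$. Superadditivity bounds this by $\beta/(D-1)$.

The triangle inequality and cut-and-paste now give

$$\begin{aligned}\mathsf d(P_{xy},P_{xy'})&\le\mathsf d(P_{xy},P_{x'y})+\mathsf d(P_{xy},P_{x'y'})\\&\le2\,\mathsf d(P_{xy},P_{x'y})+\mathsf d(P_{x'y},P_{x'y'}).\end{aligned}$$

Averaged over $(i',z')$, the laws $P_{xy}$ and $P_{xy'}$ become the laws of $\Pi$ given $X_g=x$ in worlds $0$ and $g$. So the two laws of $(X_g,\Pi)$ are at distance $O(\sqrt{\alpha+\beta/D})$.

By the rectangle property, the law of Alice's private sample $X_{>g}$ given $(X_g,\Pi)$ is the same in both worlds. Including it therefore does not change the distance. Average over $W_g$ and $g$, using concavity of the square root. ∎

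### 4.2 The input

Let $D=m^2$ and $R=\lfloor N/m^{3k+1}\rfloor\ge N^{1-\varepsilon/2}/2$. Take a forest with $R$ roots and depth $k$. Each nonleaf node has $m$ *lanes*, and each lane has $D$ children. Every nonroot node gets an independent uniform *name* in $[m^4]$.

Each insertion is routed from a root to a leaf. Its key consists of the root number, the names along the route, the insertion number and the payload. This takes at most $4v\le w$ bits.

We define the routing inductively, so that each node of depth $j$ receives exactly $m$ insertions in each *$j$-sweep*.

- A $0$-sweep gives $m$ consecutive insertions to each root in turn.
- For $j\ge1$, a *$j$-phase* consists of $m$ consecutive $(j-1)$-sweeps, which are its rounds. A $j$-sweep consists of $D$ consecutive $j$-phases.
- At the start of a $j$-sweep, every lane of every node of depth $j-1$ draws an independent uniform ordering of its $D$ children. The $p$-th child is *active* during the $p$-th phase of the sweep.
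- In each round, a node of depth $j-1$ passes its $i$-th insertion to the active child of its $i$-th lane.

The whole input is one $k$-sweep. It has $Rm^{3k+1}\in[N/2,N]$ insertions. The groups of a $j$-phase are the $G=Rm^{3j-2}$ lanes at depth $j-1$, and the phase has $mG$ insertions.

For some $j$, the $j$-phases together have at most $uN/(kB)$ expected internal probes. Apply Markov's inequality twice to the $j$-phases, each time with factor $5$. Some $j$-phase lies in the first half of its sweep and satisfies

$$\bar u\le10u/k,\qquad \mathbb E[\text{all probes in the phase}]\le10umG/B.\tag{6}$$

Fix this phase.

### 4.3 The structure cannot recognize a new range

The *descriptor* of a node of depth $j$ consists of all names in its subtree, including its own, and all orderings ever drawn in its subtree. Let $U$ consist of:

- the structure's coins and all payloads before the phase;
- the names at depths less than $j$, and the orderings drawn at depths less than $j-1$;
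- the choices of active children in all earlier $j$-phases;
- the descriptors of the depth-$j$ nodes that were active earlier in the current $j$-sweep.

Given $U$, each lane $g$ has the same number $D'\ge D/2$ of children not yet used in this sweep. Their descriptors are independent and identically distributed, and form a table $Y_g$. The active child has a uniform index $J_g$. Put $X_g=(J_g,Y_g[J_g])$, and let $V$ be all payloads of the phase.

The keys before the phase are determined by $(U,Y)$. The keys in the phase are determined by $(U,X,V)$. So our input is world $0$ of Lemma 11. World $g$ also defines a legal insertion sequence: during this phase, lane $g$ uses a fresh descriptor.

Consider the following protocol, with $U$ public. Bob, who holds $Y$, sends the cache at the start of the phase. Alice, who holds $(X,V)$, simulates the phase. She announces each probed address, and Bob returns the contents that cell had at the start of the phase.

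By (5) and (6), this protocol has

$$a=O(umw/B+1/G)=o(1),\qquad b/D'=O(uw/m)=o(1).$$

Apply Lemma 11 for each value of $(U,V)$ and average. The laws of $(U,V,X,\Pi)$ in worlds $0$ and $g$ are then at distance $o(1)$, on average over $g$.

### 4.4 Queries must probe the interval

After round $t$, let *query $g$* ask for all keys that begin with the root number and names leading to the node of lane $g$, followed by the name in $X_g$. This is a range query, and its answer contains the keys of group $g$ so far.

In world $g$, let $E_g$ be the event that the fresh name differs from the names of all children of that node, and that no nonroot node on the path to it shares its name with a sibling. Then $\Pr[\neg E_g]\le km^3/m^4=o(1)$. On $E_g$, the query has $K\le m\le B$, so it makes at most $2q$ expected probes.

For an interval $S$ before round $t$, let $p(S,t)$ be the probability in world $g$, averaged over $g$, that $E_g$ holds and query $g$ probes a cell belonging to $S$. For any family of disjoint intervals,

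$$\sum_Sp(S,t)\le2q.\tag{7}$$

We now guess the payloads of group $g$ in $S$ from

$$Z=(U,\ X,\ V\setminus V_S,\ \Pi,\ \Delta(S,t)).$$

Sample $\tilde Y$ from the law of $Y$ given $(U,X,\Pi)$ **in world $g$**. Use it to compute the state before $S$. Apply Lemma 8, run query $g$, and read the payloads from its answer. If any step is undefined or does not halt, the guess fails.

The patch is a function of $(U,V,X,\Pi)$, because Alice can compute it. In world $g$, the rectangle property makes $Y$ and $V$ independent given $(U,X,\Pi)$. So replacing $Y$ by $\tilde Y$ preserves the joint law.

With the true $Y$, the guess is right whenever the query is correct and probes no cell belonging to $S$. The success probability in world $g$, averaged over $g$, is therefore at least

$$2/3-p(S,t)-o(1).$$

The conditional success probability of this procedure is a function of $(U,V,X,\Pi)$. By Section 4.3, the same procedures satisfy the same bound in world $0$, up to another $o(1)$.

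In world $0$, $V_S$ is independent of $(U,X,Y,V\setminus V_S)$. Given these variables, $Z$ is determined by Alice's messages and the patch. Hence

$$I(V_S;Z)\le aG+O(Mw+Bw\,\mathbb E|T(S,t)|).$$

Lemma 9 gives $p(S,t)\ge1/2-O(x(S,t))$ for large $N$. Sum this over the first family of Lemma 10 and average over $t$. By (6) and (7),

$$2q\ge L(\ell-1)/4-O\big((\ell-1)u/k\big).$$

This proves Proposition 6. ∎

## 5. Proof of Proposition 7

Now we make a single query hard at all $k$ scales. Its answer contains one group from each scale. Recent insertions narrow down the possible queries, but they leave too many for the structure to fetch the older answers in advance.

### 5.1 The input

Let $G_0=\lfloor N/(km^{k+1})\rfloor\ge N^{1-\varepsilon/2}/2$ and $G_j=G_0m^j$. A *$j$-phase* has $G_j$ groups, indexed by $[G_0]\times[m]^j$. Its groups have distinct *labels*. The input is one $k$-phase, in which every label equals its index.

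A $0$-phase inserts nothing. For $j\ge1$, a $j$-phase has $m$ rounds, and each round does two things.

1. It inserts one key for each group, consisting of the label, the insertion number and a payload.
2. It runs a $(j-1)$-phase. For each of its indices $c$, that phase draws an independent uniform digit $\kappa(c)\in[m]$. Its group $c$ inherits the label of group $(c,\kappa(c))$ of the enclosing $j$-phase.

There are $m^{k-j}$ phases of level $j$. Each level $j\ge1$ contributes $m^{k+1}G_0$ keys, so the total lies in $[N/2,N]$.

Choose a uniform $0$-phase $\tau$ and a uniform group in it. At time $\tau$, query all keys with that group's label.

Until Section 5.4, fix $\tau$. Let $F_j$ be the $j$-phase containing it. Let $Q_j$ be the index in $F_j$ of the queried label; it is uniform.

**The output is small.** For $1\le i\le j\le k$, at most $m^{j-i}$ phases of level $i$ have $F_j$ as their smallest common enclosing phase with $\tau$. Each inherits the queried label with probability $m^{-(j-i)}$, because its digits are independent of $Q_j$. If it does, it contributes at most $m$ keys. So $\mathbb EK\le mk^2\le B$, and the query makes at most $2q$ expected probes.

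Let $c_i$ be the expected number of insertion probes during $F_i$, including its subphases. Put

$$\eta(\tau)=\sum_{i=1}^k\frac{(w+1)c_i+1}{G_i}.$$

The average of $c_i$ over $\tau$ is at most $uN/(Bm^{k-i})\le2ukmG_i/B$. By (5),

$$\mathbb E_\tau\,\eta(\tau)=O(uk^2mw/B+k/G_0)=o(1).\tag{8}$$

### 5.2 Recent probe addresses reveal little about the query

Fix $j\ge1$. Let $O_j$ consist of the coins and all input randomness drawn before $F_{j-1}$ begins. Let $A$ be the list of addresses probed by insertions from the start of $F_{j-1}$ to $\tau$.

**Lemma 12.** $I(Q_j;O_j,A)\le\eta(\tau)$.

*Proof.* For $1\le i<j$, let $A_i$ be the part of $A$ from the start of $F_i$ to the start of $F_{i-1}$, and put $O_i=(O_{i+1},A_i)$. Then $H(A_i)\le(w+1)c_i+1$.

For $0\le i<j$, let $\Gamma_i$ be the vector that gives, for each group of $F_i$, the index in $F_j$ of its label. Its $G_i$ coordinates depend on disjoint sets of digits, so they are independent. Put

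$$\phi_i=I(\Gamma_i;O_{i+1})/G_i.$$

Then $\phi_{j-1}=0$, and $I(\Gamma_i;O_i)\le G_i\phi_i+H(A_i)$ for $i\ge1$.

The vector $\Gamma_{i-1}$ consists of the coordinates $(c,\kappa(c))$ of $\Gamma_i$. Here $\kappa$ is drawn by $F_{i-1}$, independently of $(\Gamma_i,O_i)$. The $m$ maps $c\mapsto\kappa(c)+s\pmod m$ have the same distribution, and they select disjoint sets of coordinates. Superadditivity therefore gives

$$I(\Gamma_{i-1};O_i)\le I(\Gamma_{i-1};O_i\mid\kappa)\le I(\Gamma_i;O_i)/m.$$

So $\phi_{i-1}\le\phi_i+H(A_i)/G_i$, and hence $\phi_0\le\eta(\tau)$.

Finally, $Q_j$ is a uniformly and independently chosen coordinate of $\Gamma_0$. Superadditivity gives $I(Q_j;O_1)\le\phi_0$, and $O_1$ determines $(O_j,A)$. ∎

### 5.3 Queries must probe the interval

Let $t$ be the round of $F_j$ that contains $\tau$, and let $S$ be an interval of earlier rounds of $F_j$. Here $V_S$ contains only the payloads of the groups of $F_j$ itself. Let $p(S,\tau)$ be the probability that the query probes a cell belonging to $S$.

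Write $O_j=(U,V_S)$. Let $\Xi$ be all input randomness from the start of $F_{j-1}$ to $\tau$, including the choice of the query. The variables $U$, $V_S$ and $\Xi$ are independent, and $\Xi$ determines $Q_j$.

Consider the following protocol, with $U$ public. Bob holds $V_S$ and Alice holds $\Xi$.

1. Bob sends the patch for $S$ up to the start of $F_{j-1}$, and Alice applies Lemma 8.
2. Alice simulates the insertions up to $\tau$, announcing each probed address. Bob says whether that cell still belongs to $S$, and if so sends its contents.

The transcript $\Pi$ has four properties.

- From $(U,\Pi,\Xi)$ one can compute the state at $\tau$, except on cells belonging to $S$.
- Given $(U,\Pi)$, the variables $V_S$ and $\Xi$ are independent, by the rectangle property.
- $\Pi$ is a function of $(O_j,A)$. So $I(Q_j;U,V_S,\Pi)\le\eta(\tau)$, by Lemma 12.
- Bob sends only cells of $T(S,t)$, and Alice announces only probes made in $F_{j-1}$. So

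$$I(V_S;U,\Pi)\le H(\Pi\mid U)=O\big(Bw\,\mathbb E|T(S,t)|+Mw+\eta(\tau)G_j\big).$$

To guess the payloads of group $g$ from $Z=(U,\Pi)$, sample $\tilde\Xi$ from the law of $\Xi$ given $Z$ and $Q_j=g$. Compute the resulting state and run the query. As before, an undefined step counts as failure.

For $g=Q_j$, the second property shows that replacing $\Xi$ by $\tilde\Xi$ preserves the joint law. So the guess succeeds with probability at least $2/3-p(S,\tau)$.

By the third property and Pinsker's inequality, using an independent uniform $g$ in place of $Q_j$ changes this probability by at most $\sqrt{\eta(\tau)}$. The fourth property and Lemma 9 then give, for large $N$,

$$p(S,\tau)\ge\tfrac12-O\big(\sqrt{\eta(\tau)}\big)-O\big(x(S,t)\big).\tag{9}$$

Here we used $\eta\le\sqrt\eta$ for $\eta\le1$. For $\eta>1$ the inequality is trivial.

### 5.4 Summing over the scales

In each $F_j$, take the second family of Lemma 10. Its intervals lie in $F_j$ and end before $F_{j-1}$ begins. So all the chosen intervals, over all $j$, are disjoint, and their values $p(S,\tau)$ sum to at most $2q$.

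Let $\bar u_j$ be the average load of the $j$-phases. Each probe is internal to at most one phase, so

$$\sum_{j=1}^k\bar u_j\le\frac{uN}{m^{k+1}G_0}\le2ku.$$

For uniform $\tau$, the phase $F_j$ is uniform among the $j$-phases, and its round $t$ is uniform and independent of it. Sum (9), average over $\tau$, and use (8):

$$2q\ \ge\ \frac{kL}{4}-o(kL)-O\Big(\frac{ku}{\ell}\Big).$$

Thus $L=O(q/k+u/\ell)$. This proves Proposition 7 and completes the proof of Theorem 2. ∎
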